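\documentclass[11pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}

\title{Chaotic temperature dependence\\ on an open set of finite-range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On any full shift with at least two symbols, in any dimension $d\geq2$, we construct a finite-range potential such that none of its small finite-range perturbations has a zero-temperature limit. The range of the perturbation is arbitrary. For each of these potentials the ergodic minimizing measures form a Cantor set, every one of them is the limit of the Gibbs measures along some sequence of temperatures, and infinitely many first-order phase transitions occur as the system is cooled. Nonconvergence at zero temperature therefore requires no tuning of the interaction. This answers, for finite-range potentials, a question of Gayral and Sablik.
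\end{abstract}

\section{Introduction and main results}

Let $A$ be a finite alphabet and let $\sigma$ be the shift action on $\Sigma:=A^{\Z^d}$. A potential is a continuous function $H:\Sigma\to\mathbb R$. It has \emph{finite range} if it depends on finitely many coordinates. Its pressure at inverse temperature $\beta$ is
\[
P(\beta):=\max\Big\{h(\mu)-\beta\int H\,d\mu\;:\;\mu\text{ is an invariant probability}\Big\},
\]
where $h$ is the entropy per site. We call \emph{Gibbs measure} any maximizer $\mu_\beta$. For finite-range potentials these are the invariant solutions of the Dobrushin--Lanford--Ruelle equations \cite{Ruelle}. Their accumulation points as $\beta\to+\infty$ are \emph{minimizing measures}, that is, they minimize $\int H\,d\mu$. The potential is \emph{chaotic} if no choice of $(\mu_\beta)$ converges. It has a \emph{first-order transition} at $\beta$ if $P$ is not differentiable there. The question we address is whether chaos can survive a small error in the interaction.

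In dimension one, finite-range potentials are never chaotic \cite{Bremont}. The first chaotic model, with spins on the circle, is due to van Enter and Ruszel \cite{ER}. Chazottes and Hochman \cite{CH} found examples on finite alphabets, of finite range when $d\geq3$. Finite-range examples for $d=2$ were obtained by Chazottes and Shinoda \cite{CS} and by Barbieri, Bissacot, Dalle Vedove and Thieullen \cite{BBDT}. Gayral, Sablik and Taati \cite{GST} then characterized the sets of accumulation points of computable uniformly chaotic models.

The available results on perturbations all suggest that the phenomenon is fragile. Coronel and Rivera-Letelier \cite{CRL} showed that the low-temperature behavior may depend sensitively on the potential. In the phase diagram of double-well potentials computed by Bissacot, Garibaldi and Thieullen \cite{BGT}, nonselection is confined to the single point where both Peierls barriers vanish. Gayral and Sablik \cite{GS} built finite-range chaotic potentials that become convergent after an arbitrarily small perturbation. They called a potential \emph{robustly chaotic} if a whole neighborhood of it is chaotic, and left the existence of such potentials open.

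We prove that robustly chaotic finite-range potentials exist in every dimension $d\geq2$. Perturbations are measured in a weighted version of the summable variation norm, which is weaker than the Lipschitz norm.

\begin{definition}
For a potential $\psi$ and $n\geq1$, let $\var(\psi,n)$ be the supremum of $|\psi(x)-\psi(y)|$ over all $x,y$ that agree on $[-n,n]^d$. We put
\[
\|\psi\|:=\|\psi\|_\infty+\sum_{n\geq1}n^{125d}\var(\psi,n).
\]
\end{definition}

Let $\Omega:=\{0,1\}^{\mathbb N}$. We regard an integer $k\geq0$ as a point of $\Omega$ through its binary expansion, least significant digit first. Every cylinder of $\Omega$ contains infinitely many integers.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $|A|\geq2$. There exist a finite-range potential $H$, a number $\epsilon>0$, a continuous injective family $(\nu_\omega)_{\omega\in\Omega}$ of ergodic measures and a sequence $\beta_k\to+\infty$ with the following properties. Let $\|\psi\|<\epsilon$, and let $K_\psi\subset\Omega$ be the set where $\omega\mapsto\int\psi\,d\nu_\omega$ is minimal.
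\begin{enumerate}
\item\label{it:ground} The ergodic minimizing measures of $H+\psi$ are the $\nu_\omega$ with $\omega\in K_\psi$. If $\psi$ has finite range, $K_\psi$ is a nonempty finite union of cylinders.
\item\label{it:chaos} Let $\psi$ have finite range and $\omega\in K_\psi$. If $k\to+\infty$ along integers that converge to $\omega$ in $\Omega$, then $\mu_{\beta_k}\to\nu_\omega$ for every choice of Gibbs measures $\mu_{\beta_k}$ of $H+\psi$.
\item\label{it:first} If $\psi$ has finite range, then $H+\psi$ has first-order transitions at arbitrarily large $\beta$.
\end{enumerate}
For a suitable alphabet, $H$ can be taken to be a sum of one-site terms and nearest-neighbor pair terms.
\end{theorem}

Items \ref{it:ground} and \ref{it:chaos} give at once the following statement.

\begin{corollary}
Every finite-range potential at distance less than $\epsilon$ from $H$ is chaotic. In particular, for all large $r$, the chaotic potentials have nonempty interior in the finite-dimensional space of potentials depending on $[-r,r]^d$.
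\end{corollary}

The hypothesis $d\geq2$ is necessary by \cite{Bremont}. The restriction to finite range is necessary as well, and the local observable that detects the oscillation has to depend on the perturbation (proposition~\ref{prop:sharp}).

Infinite sequences of first-order transitions were known for continuous spins \cite{ES} and for continuous potentials of infinite range \cite{KQW}. Mi\c{e}kisz \cite{M90} gave a finite-range model having Gibbs states of arbitrarily large period at low temperature. We know of no earlier proof of the conclusion of item~\ref{it:first} for a single finite-range potential on a full shift with finitely many symbols.

Let us describe the obstacle. A periodic minimizing measure becomes the only one when the large patterns it avoids are penalized. A robustly chaotic potential must therefore have nonperiodic ground states that resist perturbation, which is not the case for Robinson's tilings \cite{MR,GQS}. Moreover, two ground states whose energies differ by any positive amount cannot both be accumulation points. So every finite-range perturbation must leave an \emph{exact} degeneracy.

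We obtain both properties from a hierarchy of tile sets in which all the macro-tiles built from a given class of tiles contain each tile the same number of times, apart from an explicit one-bit exception. A local function then cannot distinguish, on average, what happens at the higher levels. At each level we place two wells of high entropy and small positive energy. The wells of level $k$ attract the Gibbs measures towards $\nu_k$ at temperature $\beta_k^{-1}$, and at a lower temperature they exchange stability.

Several ingredients come from earlier work. The hierarchy is built with the fixed-point method of Durand, Romashchenko and Shen \cite{DRS}. Selection by an entropy that disappears at a larger scale is the mechanism of \cite{ER,CH}, and ground states carrying one bit per level appear in \cite{GST}. The link between stability and fluctuations of pattern counts is due to Mi\c{e}kisz \cite{M97}. The new ingredients are the exact balance, which is similar in spirit to the constant-weight encodings of circuit design, and the reduction of the potential that it yields.

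The hierarchy is constructed in section~\ref{sec:tiles}, and only proposition~\ref{prop:hierarchy} is needed afterwards. Section~\ref{sec:reduced} defines $H$ and proves item~\ref{it:ground}. Items \ref{it:chaos} and \ref{it:first} are proved, independently of each other, in sections \ref{sec:chaos} and \ref{sec:first}. Distances in $\Z^d$ refer to the sup norm, a \emph{box} is a product of finite integer intervals, and $\ee_1,\dots,\ee_d$ is the canonical basis.

\section{A balanced hierarchy of tile sets}\label{sec:tiles}

A \emph{tile set} is a finite set whose elements carry a color on each of the $2d$ faces $(i,\pm)$ of a unit cube. Distinct tiles may have the same colors. Some tiles are declared \emph{charged}. A pattern of tiles on a box is \emph{valid} if adjacent tiles match, that is, show the same color on their common face.

Given an integer $n_0$, we put
\[
n_k:=5^kn_0,\qquad M_k:=b\,2^{(d+2)n_k},
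\]
where the integer $b$, depending only on $d$, is fixed below. Let $v_k$ be the word formed by the first $k-1$ digits of $k\in\Omega$.

The tile set $T_k$ of level $k$ will be a disjoint union of \emph{classes} with pairwise disjoint sets of colors, so that a valid pattern uses a single class. There is one \emph{regular} class $T_v$ for each word $v\in\{0,1\}^k$. For $k\geq1$ there are two more classes.

\begin{definition}\label{def:wells}
For $\alpha\in\{1,2\}$, a tile of the \emph{well} $W_k^\alpha$ consists of an address $z\in(\Z/M_k)^d$ and a \emph{label} in $\{0,1\}^{\alpha n_k^2}$. Its faces $(i,-)$ and $(i,+)$ have the colors $(\alpha,z)$ and $(\alpha,z+\ee_i)$. It is charged if $z=a\ee_1$ with $0\leq a<2\alpha-1$.
\end{definition}

A tiling by $W_k^\alpha$ thus has periodic addresses, free labels, and $2\alpha-1$ charged tiles per period. We call $T_v$ the \emph{parent} of $T_{v0}$ and $T_{v1}$, and $T_{v_k}$ the parent of $W_k^1$ and $W_k^2$. The parent of a tile is the parent of its class.

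\begin{proposition}\label{prop:hierarchy}
There are constants $b,C$, depending only on $d$, such that for every large $n_0$ there exist regular classes and injective maps $S:T_{k+1}\to T_k^{[0,M_k)^d}$, $k\geq0$, with the following properties.
\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} $T_k$ has at most $e^{Cn_k}$ regular tiles, and each regular class has an uncharged tile.
\item\label{H2} $S(t)$ is a valid pattern over the parent of $t$. Two patterns $S(t),S(t')$ placed face to face match if, and only if, $t$ and $t'$ do.
\item\label{H3} In a valid pattern of regular tiles of level $k$ on a box, every sub-box at distance at least $2M_k$ from the complement is contained in a box tiled face to face by patterns $S(t)$. A tile found at a corner of some $S(t)$ occurs at no other position of any $S(t')$.
\item\label{H4} The tile at a boundary position $z$ of $S(t)$ depends only on $z$, on the parent of $t$ and, if $z$ lies on a single face of the cube, on the color of $t$ on that face.
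\item\label{H5} The number of occurrences of each tile in $S(t)$ depends only on the parent of $t$ and on whether $t$ is charged. The pattern $S(t)$ has exactly one charged tile if $t$ is charged, and none otherwise.
\end{enumerate}
\end{proposition}

The essential property is \ref{H5}. In the usual fixed-point construction it fails for two reasons: the symbols of a computation depend on its input, and the tiles that carry them know their position. The next two lemmas deal with these in turn.

\begin{definition}
A \emph{rule} over a finite set $D$ is a set $R\subset D^{2d}$ of \emph{states} $s=(s_i^\pm)$, some of which are declared charged. A \emph{board} of size $N$ assigns a rule to each cell of a cube of side $N$. A \emph{solution} puts a datum from $D$ on every face of every cell, one datum per common face, so that each cell sees a state of its rule. The \emph{census} of a solution records, for each pair $(R,s)$, the number of cells with rule $R$ and state $s$.
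\end{definition}

\begin{lemma}\label{lem:gadget}
For every finite set $D$ there are a finite set $D'$, an integer $b$ and an injective map $\chi:D\to(D')^{b^{d-1}}$ with the following property. For every rule $R$ over $D$ there is a board $G_R$ of size $b$ over $D'$ whose solutions are in bijection with the states of $R$, and such that:
\begin{enumerate}
\item the solution associated with $s$ displays $\chi(s_i^\pm)$ on the side $(i,\pm)$;
\item it has one charged cell if $s$ is charged, and none otherwise;
\item if $R$ has no charged state, all solutions have the same census.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $D$ with $\Z/m$, and put $\kappa:=(m^{2d})!$, $b:=m\kappa+4$ and $D':=\{0,\dots,\kappa-1\}\cup\{\bot\}$. Residues are stored in $D'$ through their least nonnegative representatives. If $R$ is empty we use empty rules. Otherwise we enumerate its states as $s(u)$, $u\in\Z/|R|$, and note that $|R|$ divides $\kappa$. The board occupies $[-2,m\kappa+2)^d$. Every face not mentioned below is required to carry $\bot$.

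A cell of the \emph{core} $[0,m\kappa)^d$ must have one value $u\in\Z/|R|$ on all its lower faces and $u+1$ on all its upper faces. The value at a cell $c$ is then $t+c_1+\dots+c_d$, where $t$ is the value at the cell $0$. We index the faces on a side of the core by the remaining coordinates $y\in[0,m\kappa)^{d-1}$, and write $|y|:=y_1+\dots+y_{d-1}$. On every side, the face $y$ carries $t+|y|$.

Two cells separate the face $y$ on the side $(i,\pm)$ from the outside. The \emph{inner} one receives any $u\in\Z/|R|$ and passes on
\[
s(u)_i^\pm+\lfloor y_1/\kappa\rfloor\in\Z/m .
\]
The \emph{outer} one receives any $\delta\in\Z/m$. It passes on $\delta$ if $\kappa$ divides $|y|$, and $\bot$ otherwise.

There is one solution for each $t$. On the side $(i,\pm)$ it displays $s(t)_i^\pm+\lfloor y_1/\kappa\rfloor$ where $\kappa$ divides $|y|$, and $\bot$ elsewhere. This defines $\chi$ and gives item 1. For item 2, we declare the state $u$ of the cell $0$ charged when $s(u)$ is.

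For item 3, we partition the cells into groups with a common rule, in such a way that every solution takes each state of that rule equally often in the group. The core is one group. For the inner cells, fix the side, $y_2,\dots,y_{d-1}$ and $\lfloor y_1/\kappa\rfloor$. The $\kappa$ values $t+|y|$ are then equidistributed modulo $|R|$. For the outer cells, fix the side, $y_2,\dots,y_{d-1}$ and $y_1\bmod\kappa$. Then $s(t+|y|)$ is constant, and the $m$ received data run through $\Z/m$. Each remaining cell has a single state.
\end{proof}

\begin{lemma}\label{lem:scaffold}
Let $\theta$ be a board of size $N\geq2$ over $D'$, let $Q\geq2N^d+6$ be even, and let $M:=QN$. There are a tile set $T(\theta)$ with at most $M^d+C(d,D')$ tiles and an injective map from the solutions of $\theta$ to valid patterns on a cube of side $M$, called macro-tiles, with the following properties.
\begin{enumerate}
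\item Two macro-tiles match if, and only if, their solutions display the same data on the common side. The tile at a boundary position depends only on that position and, if it lies on a single side, on the data displayed on that side.
\item The number of occurrences of each tile in a macro-tile depends only on the census. There are as many charged tiles as charged cells.
\item In a valid pattern on a box, every sub-box at distance at least $2M$ from the complement is contained in a box tiled face to face by macro-tiles. A corner tile of a macro-tile occurs at no other position of any macro-tile.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part 1. The tiles.} Index the cells of $\theta$ by $c\in(\Z/N)^d$, and number them by $\#c\in[0,N^d)$ using base $N$. We split $(\Z/M)^d$ into three kinds of sites. The \emph{junctions} are the points $Qc$. The \emph{wire} $(c,i)$ consists of the sites $Qc+a\ee_i$, $0<a<Q$. The remaining sites, those with at least two coordinates not divisible by $Q$, form the \emph{scaffold}. The site $Qc+a\ee_i$ receives the \emph{tag}
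\[
(i,\theta(c))\ \text{ if }a=1,\qquad (i,\mathrm{mark})\ \text{ if }a=2+\#c,\qquad (i,\mathrm{plain})\ \text{ otherwise.}
\]
Its lateral neighbors, those in the directions other than $i$, belong to the scaffold. There are three kinds of tiles.
\begin{itemize}
\item One junction tile for each rule $R$ and each state $s\in R$. Its faces $(i,-)$ and $(i,+)$ have the colors $s_i^-$ and $(s_i^+,R)$. It is charged if $s$ is. No other tile is charged.
\item One wire tile for each tag $g$ and each $\delta\in D'$. Its two faces in the direction of the tag have color $\delta$, except that the lower one has color $(\delta,R)$ when $g=(i,R)$. Its lower lateral faces have color $(g,-)$ and its upper lateral faces have color $(g,+)$.
\item One scaffold tile for each scaffold site, called its address. The face between two scaffold sites $z$ and $z+\ee_i$ has color $(z,i)$. A face shared with a wire site has the lateral color prescribed by the tag of that site.
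\end{itemize}
The different types of colors are understood to be distinct. Note that junction tiles and wire tiles do not record $c$.

The macro-tile of a solution is the pattern on $[-Q/2,M-Q/2)^d$ in which each scaffold site has its own tile, the junction $Qc$ has the rule and the state of the cell $c$, and each wire site has its tag and the datum of the face of the board that the wire crosses.

\emph{Part 2. Items 1 and 2.} A boundary site of a macro-tile belongs either to the scaffold or to a wire crossing a single side perpendicularly. This gives item 1. For item 2, cut the macro-tile into the cubes $Qc+[-Q/2,Q/2)^d$. The scaffold tiles never change. If the cell $c$ has rule $R$ and state $s$, the other tiles of its cube are the junction $(R,s)$ and, for each direction $i$:
\begin{itemize}
\item $Q/2$ plain wire tiles with datum $s_i^-$;
\item one tile tagged $(i,R)$, one marked tile and $Q/2-3$ plain tiles, all with datum $s_i^+$.
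\end{itemize}
This list depends only on $(R,s)$.

\emph{Part 3. Item 3.} The corners are scaffold sites, and each address occurs once in a macro-tile. This proves the second assertion.

In a valid pattern, the upper neighbors of a junction tile are wire tiles, and the lateral neighbors of a wire tile are scaffold tiles. So there is a scaffold tile within distance $2$ of the given sub-box. Translate the pattern so that this tile sits at its address. Say that a site is \emph{in place} if its tile has the kind, and the address, tag or rule, prescribed for that site modulo $M$. The colors force every tile adjacent to a scaffold tile in place to be in place. They also force a junction to be in place when the first site of one of its wires is.

Call \emph{chamber} a cube $Qc+[0,Q]^d$ contained in the domain. The scaffold sites of a chamber are connected, and each of its wire sites is adjacent to one of them. So if one scaffold site of a chamber is in place, then so are all its scaffold sites, all its wire sites, and its lowest junction $Qc$.

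This property passes to any chamber sharing a side with the first. For $d\geq3$ the two chambers have a common scaffold site. For $d=2$ they share a wire $(c,i)$, which is in place. In the second chamber, the tile beside the first site of this wire is a scaffold tile whose address lies beside the first site of some wire $(c',i)$, on the same side. The scaffold tiles that follow it in the direction $i$ display the tags of $(c',i)$. The two marks must coincide, so $c'=c$ and these tiles are in place.

The property therefore holds for all chambers. Every cube $Mz+[-Q/2,M-Q/2)^d$ meeting the sub-box is at distance more than $Q$ from the complement of the domain, so all its sites are in place. Data are constant along wires and obey the rules at junctions. Hence such a cube carries a macro-tile.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:hierarchy}]
\emph{Part 1. A board that computes.} Let $\Gamma:=\{0,1\}^{2d+1}$. A word over $\Gamma$ has one track for each face $(i,\pm)$ and one extra track. Fix a deterministic universal Turing machine $U$ with one semi-infinite tape. Its input consists of a word $\pi\#1^{n_0}\#v$, a word $\xi$ over $\Gamma$ and a bit $\iota$, written in parallel from the first square. It runs the program $\pi$ on this entire input, with polynomial slowdown. If the program accepts, $U$ stops on the first square in an accepting state.

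Let $n_0$ be large, let $\pi$ be any program of length at most $n_0$, and let $v\in\{0,1\}^k$. Put $N_k:=2^{n_k}$ and $\ell_k:=n_k^3$. In each cell $c$ of $[0,N_k)^d$ we write a bit and two letters of $\Gamma\cup\{\text{blank}\}$, subject to these conditions:
\begin{itemize}
\item adjacent cells have the same bit;
\item the first letter can change only in the direction $1$, and the second only in the direction $2$;
\item the two letters agree when $c_1=c_2$, and the first is blank exactly when $c_1\geq\ell_{k+1}$.
\end{itemize}
The cell $c$ thus holds $(\iota,\xi_{c_1},\xi_{c_2})$ for one bit $\iota$ and one word $\xi\in\Gamma^{\ell_{k+1}}$ followed by blanks.

The cells $(c_1,c_2,0,\dots,0)$ also hold the content of the square $c_1$ of the tape, including the state of the head if it is there, at the times $c_2$ and $c_2+1$. We require the initial tape to be $(\pi\#1^{n_0}\#v,\xi,\iota)$, the transitions to be those of $U$, and the machine to have accepted at time $N_k-1$.

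Each condition involves one cell and its nearest neighbors. We turn this system into a board by writing on each interior face the contents of the two adjacent cells. A boundary face of the cell $c$ on the side $(i,\pm)$ displays the track $(i,\pm)$ of $\xi_{c_1}$ if $i\neq1$, and of $\xi_{c_2}$ if $i=1$. The charged states are those of the cell $c^*:=(N_k-1,\dots,N_k-1)$ in which $\iota=1$. The data set $D$ of this board depends only on $d$ and $U$.

Let $b$ be given by lemma~\ref{lem:gadget} for this set $D$. Replace each cell, with rule $R$, by $G_R$. Since $\chi$ is injective, the solutions of the resulting board $\theta_v$, of size $bN_k$, are in bijection with those of the first. Apply lemma~\ref{lem:scaffold} with $Q=N_k^{d+1}$, so that $M=M_k$. Let $T_v$ be $T(\theta_v)$ with $v$ added to every tile and every color. Together with the wells, this defines $T_k$ for all $k$, in terms of $(\pi,n_0)$. Property \ref{H1} holds.

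\emph{Part 2. The choice of the program.} A tile or a color of level $k$ is specified by its class, at most one address, at most one label and a bounded amount of other data. We encode it by listing these items in binary and padding to length $\ell_k$. The \emph{description} of a tile is the word of $\Gamma^{\ell_k}$ whose tracks are the codes of its $2d$ colors and its own code.

Consider the following question about an input $(\pi\#1^{n_0}\#v,\xi,\iota)$. In the tile sets defined by $(\pi,n_0)$, is $\xi$ the description of a tile with parent $T_v$, which is charged if and only if $\iota=1$? This is decidable in time polynomial in the length of the input. One first checks that the parameters are admissible and that $|\xi|=\ell_{k+1}$, where $k=|v|$. Finding the tag or the rule at a given address then requires arithmetic on integers with $O(n_{k+1})$ digits, reading one letter of $\pi\#1^{n_0}\#v0$ or $\pi\#1^{n_0}\#v1$, and consulting fixed finite tables. The program $\pi$ is never run.

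From now on $\pi$ is a program deciding this question in polynomial time. It does not depend on $n_0$. The inputs occurring in the board associated with $v$ have length $O(n_k^3)$, so $U$ halts on them in time polynomial in $n_k$. If $n_0$ is large, both the length and the time are less than $N_k/2$ for every $k$.

\emph{Part 3. Conclusion.} The solutions of $\theta_v$ now correspond bijectively to the tiles $t$ with parent $T_v$. Let $S(t)$ be the corresponding macro-tile. The data displayed on a side encode the color of $t$ on that side injectively, and in the same way on opposite sides. Hence \ref{H2}, \ref{H3} and \ref{H4} follow from items 1 and 3 of lemma~\ref{lem:scaffold}.

The letters and the tape squares held by $c^*$ and its neighbors are blank. So the state of $c^*$, and the solution of the board that replaces it, depend only on $\iota$. The board replacing any other cell has a constant census, by lemma~\ref{lem:gadget}. The census of a solution of $\theta_v$ thus depends only on $\iota$, and the number of charged cells is $\iota$. Item 2 of lemma~\ref{lem:scaffold} gives \ref{H5}.
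\end{proof}

\section{Reduced potentials and minimizing measures}\label{sec:reduced}

Fix a large $n_0$. We first represent the tiles of level $0$ by an injective map $S_0:T_0\to A^{[0,L_0)^d}$. For the nearest-neighbor statement, take $A=T_0$, $L_0=1$ and the identity map. For a given alphabet $A\supset\{0,1\}$, take $m=n_0^2$ and $L_0=2m+3$. Each line of $S_0(t)$ parallel to $\ee_1$ then carries a word $1^{m+1}0w0$, where $w\in\{0,1\}^m$ encodes $t$ and the position of the line in the cube. Two words of this form cannot overlap with a nonzero shift. In both cases, two occurrences of patterns $S_0(t),S_0(t')$ in a configuration occupy equal or disjoint cubes.

Put $L_{k+1}:=M_kL_k$, and define $S_{k+1}(t)\in A^{[0,L_{k+1})^d}$ by applying $S_k$ to each tile of $S(t)$. These maps are injective. For large $n_0$ we have $L_0^3\leq M_0$ and $M_k^4\leq M_{k+1}\leq M_k^5$, and therefore
\begin{equation}\label{eq:scales}
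L_k^3\leq M_k,\qquad L_{k+1}\leq M_0L_k^5,\qquad \ln L_{k+1}\leq Cn_k .
\end{equation}
Here and below, $C$ denotes constants that depend only on $d$, $A$ and $n_0$.

A \emph{$k$-supertile} of $x\in\Sigma$ is a cube on which $x$ is a translate of $S_k(t)$ for some $t\in T_k$. It inherits the class, the parent, the charge and the label of $t$. A \emph{$k$-array} is a box tiled face to face by $k$-supertiles whose tiles form a valid pattern.

\begin{definition}
A site $u$ is a \emph{fault} of $x$ in the direction $i$ unless it lies in a $0$-supertile $\Delta$ such that $\Delta+L_0\ee_i$ is a matching $0$-supertile. It is a \emph{charge} if it is the lowest corner of a charged $0$-supertile. A \emph{defect} is a fault or a charge. With $J:=8\cdot5^d$, we define
\[
H(x):=J\sum_{i=1}^d\mathbf 1\{0\text{ is a fault in the direction }i\}+\mathbf 1\{0\text{ is a charge}\}.
\]
\end{definition}

This potential has finite range. When $A=T_0$ it is a sum of nearest-neighbor pair terms and a one-site term.

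\begin{lemma}\label{lem:arrays}
Let $x\in\Sigma$ and $k\geq0$.
\begin{enumerate}
\item Two $k$-supertiles of $x$ are equal or disjoint.
\item Let $\Lambda$ be a box with no fault within distance $4L_k$. Then either $\Lambda$ is contained in a $k$-array, or else no $k$-supertile meets $\Lambda$ and there is a charge within distance $4L_k$ of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$, item 1 holds by the choice of $S_0$. For item 2, start from the supertile containing the lowest corner of $\Lambda$ and move in the positive directions. We now pass from $k$ to $k+1$.

\emph{Item 1.} If two $(k+1)$-supertiles meet, their intersection is a union of common $k$-supertiles, one of which is at a corner of the first. By \ref{H3} it has the same position in the second.

\emph{Item 2.} Let $\Lambda'$ be the $3L_{k+1}$-neighborhood of $\Lambda$. It has no fault within distance $4L_k$. If the second alternative holds for $\Lambda'$ at level $k$, it holds for $\Lambda$ at level $k+1$. Otherwise $\Lambda'$ lies in a $k$-array. If the class of this array is regular, \ref{H3} and \ref{H2} give a $(k+1)$-array containing $\Lambda$. If the class is a well, $\Lambda'$ contains a full period, hence a charge. In that case no $(k+1)$-supertile meets $\Lambda$, by item 1, since such a supertile is made of regular $k$-supertiles.
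\end{proof}

The supertiles containing the origin are therefore nested. The words $v$ such that the origin lies in a supertile of class $T_v$ are prefixes of one another. We let $\omega(x)\in\Omega$ be their union, completed by zeros if it is finite. Each digit of $\omega(x)$ is a finite-range function of $x$.

The next lemma is the consequence of the balance that we need. Its first step is the property known as forcing the border \cite{Kellendonk}.

\begin{lemma}\label{lem:sums}
Let $\phi$ depend on the coordinates in $[-L_j,L_j]^d$. Let $\Delta$ be a $(j+2)$-supertile of $x$ at the center of an array of $3^d$ such supertiles. Then $\sum_{u\in\Delta}\phi(\sigma^ux)$ depends only on the parent of $\Delta$ and on whether $\Delta$ is charged.
\end{lemma}

\begin{proof}
Let $\Delta'\subset\Delta$ be a $(j+1)$-supertile, with tile $t$. It is the center of a $(j+1)$-array of $3^d$ supertiles. By \ref{H4}, the $j$-supertiles that surround $\Delta'$ are determined by $t$. Indeed, each one either lies on several faces of its own $(j+1)$-supertile, or lies on a single face, which is shared with $\Delta'$. So the sum of $\phi(\sigma^ux)$ over $u\in\Delta'$ is a function of $t$ alone. We add these sums and apply \ref{H5}.
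\end{proof}

\begin{lemma}\label{lem:transport}
Let $\phi$ depend on the coordinates in $[-L_j,L_j]^d$. There are a function $g_\phi$ on $\Omega$, depending on the first $j+1$ digits, and a finite-range potential $\eta_\phi$, such that
\[
\|g_\phi\|_\infty\leq\|\phi\|_\infty,\qquad |\eta_\phi|\leq2(13L_{j+2})^d\,\|\phi\|_\infty\,H,
\]
and, for every invariant probability $\mu$,
\begin{equation}\label{eq:transport}
\int\phi\,d\mu=\int g_\phi(\omega(x))\,d\mu(x)+\int\eta_\phi\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Write $L:=L_{j+2}$. For $v\in\{0,1\}^{j+1}$, let $L^dg_\phi(v)$ be the sum in lemma~\ref{lem:sums} for an uncharged supertile with parent $T_v$. Such supertiles exist inside $S_{j+3}(t)$, for any uncharged $t\in T_{v00}$. Put $f(x):=\phi(x)-g_\phi(\omega(x))$.

Call a $(j+2)$-supertile \emph{clean} if it has no defect within distance $5L$. By lemma~\ref{lem:arrays}, a clean supertile is uncharged and is the center of an array, so the sum of $f(\sigma^ux)$ over it is zero. By the same lemma, a site that lies in no clean supertile has a defect within distance $6L$.

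Move the quantity $f(\sigma^ux)$ from each site $u$ to the lowest corner of the clean supertile containing $u$, if there is one. Otherwise move it to the nearest defect, breaking ties lexicographically. Let $\eta_\phi(x)$ be the total received by the origin. The rule is local and commutes with the shift, so $f-\eta_\phi$ is a finite sum of coboundaries. This gives \eqref{eq:transport}. The total is zero unless the origin is a defect, in which case $H\geq1$ and at most $(13L)^d$ sites contribute.
\end{proof}

Let $X$ be the subshift of configurations without defect. If $x\in X$, every box lies in a $(k+1)$-array, whose $k$-supertiles all belong to one regular class. So $\omega$ is shift-invariant on $X$, and $X$ is partitioned into the subshifts $X_\omega$ on which it is constant.

Each $X_\omega$ is nonempty. To see this, take an uncharged tile $t_k$ in the class given by the first $k$ digits of $\omega$, center $S_k(t_k)$ at the origin and extract a limit. By \eqref{eq:transport}, an invariant probability on $X_\omega$ gives the integral $g_\phi(\omega)$ to every finite-range $\phi$. Hence $X_\omega$ has a unique invariant probability $\nu_\omega$, and
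\begin{equation}\label{eq:nu}
\int\phi\,d\nu_\omega=g_\phi(\omega).
\end{equation}
The measures $\nu_\omega$ are ergodic, have disjoint supports and depend continuously on $\omega$. We use \eqref{eq:nu} to define $g_\phi$ for every potential $\phi$.

\begin{proposition}\label{prop:reduced}
There is $\epsilon>0$ with the following property. For every $\psi$ with $\|\psi\|<\epsilon$ there is a potential
\[
\tilde H=H+\eta+G,\qquad |\eta|\leq\tfrac1{10}H,\qquad G(x):=g_\psi(\omega(x))-\min g_\psi,
\]
such that $\int\tilde H\,d\mu=\int(H+\psi)\,d\mu-\min g_\psi$ for every invariant probability $\mu$. If $\psi$ has finite range, then so has $\tilde H$, and $g_\psi$ depends on finitely many digits.
\end{proposition}

\begin{proof}
Let $\psi^{(j)}(x)$ be the value of $\psi$ at the configuration equal to $x$ on $[-L_j,L_j]^d$ and to a fixed symbol elsewhere. Put $\psi_0:=\psi^{(0)}$ and $\psi_j:=\psi^{(j)}-\psi^{(j-1)}$. Then $\psi=\sum_j\psi_j$, the sum is finite if $\psi$ has finite range, and $\|\psi_j\|_\infty\leq\var(\psi,L_{j-1})$ for $j\geq1$. By \eqref{eq:scales}, $L_{j+2}\leq CL_{j-1}^{125}$. Therefore
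\[
\sum_{j\geq0}2(13L_{j+2})^d\|\psi_j\|_\infty\leq C\|\psi\| .
\]
We apply lemma~\ref{lem:transport} to each $\psi_j$, and take $\eta:=\sum_j\eta_{\psi_j}$ and $\epsilon:=1/(10C)$.
\end{proof}

We call $\tilde H$ the \emph{reduced potential}. It has the same Gibbs measures and minimizing measures as $H+\psi$, and the two pressures differ by a linear function of $\beta$.

\begin{proof}[Proof of item \ref{it:ground} of theorem~\ref{thm:main}]
We have $\frac9{10}H+G\leq\tilde H\leq\frac{11}{10}H+G$, with $H,G\geq0$. So $\int\tilde H\,d\mu\geq0$, with equality if and only if $\mu$ is carried by the union of the $X_\omega$, $\omega\in K_\psi$. An ergodic measure with this property is carried by a single $X_\omega$, and equals $\nu_\omega$. If $\psi$ has finite range, $K_\psi$ is the set of minima of a function of finitely many digits.
\end{proof}

\section{The nonselection property}\label{sec:chaos}

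In the proofs of items \ref{it:chaos} and \ref{it:first}, $\psi$ has finite range, $\|\psi\|<\epsilon$, and $k$ is a large integer belonging to $K_\psi$. We put
\[
\lambda:=n_k^2\ln2,
\]
so that a tile of $W_k^\alpha$ has $e^{\alpha\lambda}$ possible labels.

Suppose that $x$ is tiled validly by supertiles of $W_k^\alpha$. Then $\omega(x)$ begins with $v_k$, and so $G$ vanishes along the orbit of $x$. The configuration has no fault and has $2\alpha-1$ charges per period. Hence
\begin{equation}\label{eq:wellenergy}
\tfrac9{10}H\leq\tilde H\leq\tfrac{11}{10}H\quad\text{along the orbit of }x.
\end{equation}

\begin{proof}[Proof of item \ref{it:chaos} of theorem~\ref{thm:main}]
We take $\beta_k:=L_k^{3d}$. Since $K_\psi$ is open, the integers under consideration eventually belong to it. Write $L:=L_k$, and let $\mu$ be any Gibbs measure at $\beta_k$.

\emph{Part 1. A lower bound on the entropy.} Tile the space by $W_k^2$ with independent uniform labels, apply $S_k$, and translate by a uniform vector of $[0,L_{k+1})^d$. The resulting invariant measure $\mu'$ has entropy $2\lambda L^{-d}$. By \eqref{eq:wellenergy} and \eqref{eq:scales},
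\[
\beta_k\int\tilde H\,d\mu'\leq4L^{3d}L_{k+1}^{-d}\leq4L^{-d}.
\]
Therefore $h(\mu)-\beta_k\int\tilde H\,d\mu\geq(2\lambda-4)L^{-d}>0$. As $h(\mu)\leq\ln|A|$ and $\tilde H\geq\frac9{10}H$, we obtain
\begin{equation}\label{eq:apriori}
L^dh(\mu)\geq2\lambda-4,\qquad \int H\,d\mu\leq CL^{-3d}.
\end{equation}

\emph{Part 2. An upper bound on the entropy.} Let $\Lambda:=[0,L^2)^d$, and let $\mathcal E_0$ be the event that there is a defect within distance $4L$ of $\Lambda$. By \eqref{eq:apriori}, $\mu(\mathcal E_0)\leq CL^{-d}$. Outside $\mathcal E_0$, the box $\Lambda$ lies in a $k$-array, by lemma~\ref{lem:arrays}. We split the complement of $\mathcal E_0$ into $\mathcal E_1$ and $\mathcal E_2$, according to whether the class of this array is regular or a well.

On these two events, $x|_\Lambda$ is determined by one of $L^d$ offsets and by at most $(L+1)^d$ tiles of level $k$. Each tile has at most $e^{Cn_k}$ possible values on $\mathcal E_1$, by \ref{H1}, and at most $e^{2\lambda+Cn_k}$ on $\mathcal E_2$. Since $|\Lambda|\,h(\mu)$ is at most the Shannon entropy of $x|_\Lambda$,
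\[
L^{2d}h(\mu)\leq\ln3+\mu(\mathcal E_0)L^{2d}\ln|A|+d\ln L+(L+1)^d\big(Cn_k+2\lambda\,\mu(\mathcal E_2)\big).
\]
Dividing by $L^d$ and using \eqref{eq:apriori}, we find
\[
2\lambda\leq Cn_k+(1+L^{-1})^d\,2\lambda\,\mu(\mathcal E_2).
\]
As $n_k/\lambda\to0$, it follows that $\mu(\mathcal E_2)\to1$.

\emph{Part 3. The limit.} On $\mathcal E_2$ the sequence $\omega(x)$ begins with $v_k$. Let $\phi$ have finite range. For large $k$ in our sequence, $g_\phi(\omega(x))=g_\phi(\omega)$ on $\mathcal E_2$. Moreover $\int\eta_\phi\,d\mu\to0$ by \eqref{eq:apriori}. Equations \eqref{eq:transport} and \eqref{eq:nu} now give $\int\phi\,d\mu\to\int\phi\,d\nu_\omega$.
\end{proof}

The following two observations show that item~\ref{it:chaos} cannot be extended to the whole ball, and that no fixed local observable can oscillate robustly.

\begin{proposition}\label{prop:sharp}
\begin{enumerate}
\item The potentials $\psi$ for which $H+\psi$ has a unique minimizing measure are dense in the ball $\|\psi\|<\epsilon$.
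\item For every $r$ and Lebesgue almost every potential depending on $[-r,r]^d$, the marginals of $\mu_\beta$ on $[-r,r]^d$ converge as $\beta\to+\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Item 1.} Choose $\omega^*\in K_\psi$ and add to $\psi$ the potential $\sum_j\delta_j\mathbf 1\{\omega_j(x)\neq\omega^*_j\}$. Each term has finite range, so the norm of the sum is as small as we wish for suitable $\delta_j>0$. The new set of minima is $\{\omega^*\}$.

\emph{Item 2.} The function $\Phi\mapsto\min_\mu\int\Phi\,d\mu$ is concave on this finite-dimensional space, hence differentiable almost everywhere. The marginal of any minimizing measure is a supergradient. At a point of differentiability all these marginals coincide.
\end{proof}

\section{The first-order transitions}\label{sec:first}

We compare the two wells of level $k$ by Pirogov--Sinai theory, treating the labels as a restricted ensemble in the sense of \cite{BKL}. The number of phases and of block spins grows with $k$, so we need a statement whose constants depend only on $d$. We recall the setting from \cite{Z,BI} and \cite[Chapter 7]{FV}.

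In this section, two sites are adjacent if they are at distance $1$ in the sup norm. We denote by $\partial V$ the set of sites of $V$ adjacent to $V^c$. For a finite connected set $Y$, let $\Int Y$ be the union of the finite components of $Y^c$, and let $\hat Y:=Y\cup\Int Y$. We say that $Y$ is \emph{inside} $V$ if $\hat Y\subset V\setminus\partial V$. For a translation-invariant weight $w\geq0$, let $\Xi(V,w)$ be the sum of $\prod w(Y)$ over all families of connected sets inside $V$ at pairwise distance at least $2$.

We use the following standard consequence of the cluster expansion \cite{KP}. There is $\tau_1=\tau_1(d)$ such that, if $w(Y)\leq e^{-\tau_1|Y|}$ for all $Y$, then for some $f(w)\in[0,1]$
\begin{equation}\label{eq:cluster}
\big|\ln\Xi(V,w)-f(w)|V|\big|\leq|\partial V|\qquad\text{for every finite }V.
\end{equation}
If moreover $w$ vanishes on the sets with fewer than $n$ points, then $f(w)\leq\sum_{Y\ni0}w(Y)\leq e^{-n}$.

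Let $\mathcal S$ be a finite set of spins and $\mathcal Q\subset\mathcal S$ a nonempty set of \emph{phases}. Let $F_i$, $i\in\Z^d$, be a translation-covariant family of functions with values in $\mathbb R\cup\{+\infty\}$, where $F_i$ depends on the spins in $i+\{-1,0,1\}^d$. The site $i$ is \emph{$q$-correct} if all these spins equal $q\in\mathcal Q$. We assume that $F_i$ then has a finite value $-p_q$, and we put $p:=\max_qp_q$.

A \emph{contour} $\gamma$ is a configuration whose incorrect sites form a finite nonempty connected set $Y$, its support. Its weight is $\rho(\gamma):=\exp(-\sum_{i\in Y}F_i(\gamma))$. A contour is constant on each component of $Y^c$, and is determined by its restriction to $Y$. For a finite set $V$ with connected complement, let $Z_q(V)$ be the sum of $\exp(-\sum_{i\in V}F_i)$ over the configurations in which every site of $V^c\cup\partial V$ is $q$-correct. Let $\mathbb P_V^q$ be the corresponding probability.

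\begin{lemma}\label{lem:PS}
There is $\tau_0=\tau_0(d)$ with the following property. Suppose that $\tau\geq\tau_0$ and that, for every $Y$,
\begin{equation}\label{eq:peierls}
\sum_{\gamma\text{ with support }Y}\rho(\gamma)\leq e^{(p-\tau)|Y|}.
\end{equation}
Then there is a phase $q$ with $p_q\geq p-1$ such that $\mathbb P^q_V(i\text{ is not $q$-correct})\leq e^{-\tau/2}$ for every cube $V$ and every site $i$.
\end{lemma}

\begin{proof}
This is Zahradn\'{\i}k's argument \cite{Z}, which we repeat to check the uniformity of the constants.

\emph{Part 1. The contour representation.} Let $\Int_{q'}\gamma$ be the part of $\Int Y$ on which $\gamma=q'$. Summing over the external contours, and then iterating, gives the usual identities
\begin{equation}\label{eq:contours}
Z_q(V)=\sum_{\mathcal Y}e^{p_q|V_{\mathcal Y}|}\prod_{Y\in\mathcal Y}\sum_\gamma\rho(\gamma)\prod_{q'}Z_{q'}(\Int_{q'}\gamma)=e^{p_q|V|}\,\Xi(V,w_q).
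\end{equation}
Here $\mathcal Y$ runs over the families of supports inside $V$ whose hulls $\hat Y$ are at pairwise distance at least $2$, and $V_{\mathcal Y}:=V\setminus\bigcup\hat Y$. The contour $\gamma$ has support $Y$ and equals $q$ outside $\hat Y$, and
\[
w_q(Y):=e^{-p_q|Y|}\sum_\gamma\rho(\gamma)\prod_{q'}\frac{Z_{q'}(\Int_{q'}\gamma)}{Z_q(\Int_{q'}\gamma)} .
\]
Put $c:=3^d$ and $\tau':=\tau-4c-2$, which we assume to exceed $\tau_1$. Define
\begin{gather*}
\hat w_q(Y):=\min\{w_q(Y),e^{-\tau'|Y|}\},\qquad \hat p_q:=p_q+f(\hat w_q),\\
\hat p:=\max_q\hat p_q,\qquad a_q:=\hat p-\hat p_q .
\end{gather*}
Then $p\leq\hat p$ and $p-p_q\leq a_q+1$. By \eqref{eq:cluster}, $Z_q(V)\geq e^{\hat p_q|V|-|\partial V|}$.

\emph{Part 2. An upper bound.} We show by induction on $|V|$ that $Z_q(V)\leq e^{\hat p|V|+2|\partial V|}$ for all $q$. Let $Y$ be inside $V$. Since $|\partial\Int Y|\leq c|Y|$, the induction hypothesis, the lower bound and \eqref{eq:peierls} give
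\[
w_q(Y)\leq\exp\big(-(\tau-3c-1)|Y|+a_q|\hat Y|\big).
\]
Call $Y$ \emph{small} if $a_q(1+\diam Y)\leq1$, and \emph{large} otherwise. As $|\hat Y|\leq|Y|(1+\diam Y)$, we have $w_q(Y)=\hat w_q(Y)$ for small $Y$. Any support inside the interior of a small one is small.

In \eqref{eq:contours}, fix the family $\mathcal Y$ of large external supports. The sum over the small ones is at most $e^{p_q|V_{\mathcal Y}|}\Xi(V_{\mathcal Y},\hat w_q)$. Using \eqref{eq:cluster} and $|\partial V_{\mathcal Y}|\leq|\partial V|+c\sum|Y|$, we get
\[
Z_q(V)\leq e^{\hat p|V|+|\partial V|}\sum_{\mathcal Y\text{ large}}e^{-a_q|V_{\mathcal Y}|}\prod_{Y\in\mathcal Y}e^{-(\tau-3c)|Y|}.
\]
If $a_q=0$, the last sum equals $1$. Otherwise let $w^*(Y):=e^{-\tau'|Y|}$ for large $Y$ and $w^*(Y):=0$ for small $Y$. A large set has more than $1/a_q$ points, so $f^*:=f(w^*)\leq e^{-1/a_q}\leq a_q$. By \eqref{eq:cluster},
\[
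e^{-a_q|V_{\mathcal Y}|}\leq e^{-f^*|V|}\prod_{Y\in\mathcal Y}e^{f^*|\hat Y|}\leq e^{-f^*|V|}\prod_{Y\in\mathcal Y}e^{(1+c)|Y|}\,\Xi(\Int Y,w^*).
\]
The sum over $\mathcal Y$ is thus at most $e^{-f^*|V|}\Xi(V,w^*)\leq e^{|\partial V|}$. This completes the induction.

\emph{Part 3. Conclusion.} Choose $q$ with $a_q=0$. Then $p_q\geq p-1$, and all supports are small. By \eqref{eq:contours}, a set $Y$ supports an external contour with probability at most $w_q(Y)\leq e^{-\tau'|Y|}$. A site that is not $q$-correct lies in the hull of such a set. Finally $\sum_{\hat Y\ni0}e^{-\tau'|Y|}\leq e^{-\tau/2}$ if $\tau_0(d)$ is large.
\end{proof}

\begin{proof}[Proof of item \ref{it:first} of theorem~\ref{thm:main}]
Let $P$ be the pressure of $\tilde H$. Let $k\in K_\psi$ be so large that $\tilde H$ depends on $[-L_{k-2},L_{k-2}]^d$. Put
\[
L:=L_{k+1},\qquad s:=\lambda M_k^d,\qquad I_k:=[s/3,\,2s/3].
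\]
We show that, for large $k$, $P$ fails to be differentiable somewhere in $I_k$.

\emph{Part 1. Summing over the labels.} In an arbitrary configuration, change the label of a $k$-supertile $\Delta$ belonging to a well. By item 1 of lemma~\ref{lem:arrays}, no other $k$-supertile is created, destroyed or modified.

The total energy $\sum_u\tilde H\circ\sigma^u$ does not change either. Indeed, by \ref{H4}, the modified sites are at distance more than $L_{k-1}\geq2L_{k-2}$ from the complement of $\Delta$. So the terms that change have $u\in\Delta$ and depend only on the configuration in $\Delta$. We may therefore assume that $\Delta$ is the center of a $k$-array, and then lemma~\ref{lem:sums} applies with $j=k-2$.

We take as spins the patterns on the blocks $B_i:=Li+[0,L)^d$. Let $E_i:=\sum_{u\in B_i}\tilde H\circ\sigma^u$. Let $R_i$ be the sum of $\alpha\lambda$ over the supertiles of class $W_k^\alpha$, $\alpha\in\{1,2\}$, whose lowest corner lies in $B_i$. These supertiles are disjoint, so $0\leq R_i\leq2s$. We put
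\[
F_i:=\beta E_i-R_i
\]
if they all have the zero label, and $F_i:=+\infty$ otherwise. The phases are the block patterns of the $L$-periodic configurations obtained from a tiling by $W^1_k$ or $W^2_k$ with zero labels, followed by any translation.

The factor $\exp(\sum_{i\in V}R_i)$ counts the relabelings of a configuration with zero labels, and these all have the same energy. Relabeling moves the boundary of a finite perturbation by at most one block. So, for a cube $V$, $Z_q(V)$ lies between the ordinary partition functions of $\beta\tilde H$ in a slightly smaller and a slightly larger cube, up to factors $e^{O(|\partial V|)}$ at fixed $k$ and $\beta$. By the variational principle \cite{Ruelle}, as the cube $V$ grows,
\begin{equation}\label{eq:pressure}
|V|^{-1}\ln Z_q(V)\longrightarrow L^dP(\beta)\qquad\text{for all }q\text{ and }\beta .
\end{equation}

\emph{Part 2. The two wells.} If $q$ comes from $W_k^\alpha$, then $p_q=\alpha s-\beta e_q$, where $e_q$ is the value of $E_i$ at a $q$-correct site. By \eqref{eq:wellenergy},
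\[
e_q\in[0.9,\,1.1]\ \text{ if }\alpha=1,\qquad e_q\in[2.7,\,3.3]\ \text{ if }\alpha=2 .
\]
Hence, for $\alpha=1$, we have $p_q\geq s/4$ on all of $I_k$, and $p_q\leq0.7s$ at $\beta=s/3$. For $\alpha=2$, we have $p_q\geq0.9s$ at $\beta=s/3$, and $p_q\leq0.2s$ at $\beta=2s/3$. In particular $p\geq s/4$ on $I_k$. A phase with $p_q\geq p-1$ comes from $W_k^2$ at the left end of $I_k$, and from $W_k^1$ at the right end.

\emph{Part 3. The weight of a contour.} Let $\beta\in I_k$, and let $\gamma$ be a contour with support $Y$ and $\rho(\gamma)>0$. We view it as a point of $\Sigma$. All its $k$-supertiles belonging to a well have the zero label. A correct block contains no fault and at most three charges. In particular, all faults lie in $\Lambda:=\bigcup_{i\in Y}B_i$. Let $n$ be the number of defects in $\Lambda$, and $n'$ the number of faults.

Let $i\in Y$ with $R_i>0$, and let $B_i^+$ be the union of the $3^d$ blocks around $B_i$. Suppose there were no fault within distance $4L_k$ of $B_i^+$. Since a supertile of a well meets $B_i^+$, lemma~\ref{lem:arrays} would place $B_i^+$ in a $k$-array of that well. Its labels are zero, so $i$ would be correct. Hence some block at distance at most $2$ from $i$ contains a fault, and
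\[
\sum_{i\in Y}R_i\leq2s\cdot5^dn'\leq6\cdot5^d\beta n' .
\]
On the other hand $\sum_{i\in Y}E_i\geq0.9\,(Jn'+n-n')$, with $J=8\cdot5^d$. Therefore
\begin{equation}\label{eq:weight}
\rho(\gamma)\leq e^{-0.9\beta n}\leq e^{-0.3sn}.
\end{equation}

\emph{Part 4. The number of contours.} Fix $Y$ and $n$, and cut $\Lambda$ into $M_k^d|Y|$ cubes of side $L_k$. Call such a cube \emph{dirty} if it has a defect within distance $4L_k$. There are at most $10^d(n+3^{d+1}|Y|)$ dirty cubes, and each has at most $|A|^{L_k^d}$ possible contents.

By lemma~\ref{lem:arrays}, any other cube is covered by at most $2^d$ supertiles of a $k$-array, which are regular or have the zero label. It thus has at most $e^{Cn_k}$ possible contents. The set of dirty cubes can be chosen in at most $2^{M_k^d|Y|}$ ways. Since $L_k\leq M_k$, the number of contours of positive weight with the given $Y$ and $n$ is at most
\[
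\exp\big(Cn_kM_k^d\,(|Y|+n)\big).
\]
Now $n_kM_k^d/s\to0$. Multiplying by \eqref{eq:weight} and summing over $n\geq0$, we obtain for large $k$
\[
\sum_{\gamma\text{ with support }Y}\rho(\gamma)\leq e^{s|Y|/8}\leq e^{(p-s/8)|Y|}.
\]
So \eqref{eq:peierls} holds on all of $I_k$ with $\tau=s/8$.

\emph{Part 5. A forbidden interval of energies.} Suppose that $P$ is differentiable at every point of $I_k$. Fix $\beta\in I_k$, and let $q$ be given by lemma~\ref{lem:PS}. The functions in \eqref{eq:pressure} are convex in $\beta$, so their derivatives converge at $\beta$:
\[
-L^dP'(\beta)=\lim_V\frac1{|V|}\sum_{i\in V}\mathbb E^q_V[E_i].
\]
We have $0\leq E_i\leq L^d\|\tilde H\|_\infty$, and $E_i=e_q$ with probability at least $1-e^{-s/16}$. As $\ln L\leq Cn_k$, it follows for large $k$ that
\[
\big|-L^dP'(\beta)-e_q\big|\leq L^d\|\tilde H\|_\infty\,e^{-s/16}<0.1 .
\]
Thus $-L^dP'$ maps $I_k$ into $[0.8,\,1.2]\cup[2.6,\,3.4]$. By part 2, it takes a value in the second interval at the left end of $I_k$, and a value in the first at the right end. This contradicts the intermediate value property of derivatives.

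Since $K_\psi$ contains infinitely many integers and $s\to+\infty$ with $k$, the set of first-order transitions is unbounded.
\end{proof}

\end{document}
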